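\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\g}{\mathsf{g}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\p}{\partial}
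\newcommand{\ep}{\varepsilon}
\newcommand{\indic}{\mathbf{1}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\lsa}{\lessapprox}
\let\div\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\vol}{vol}

\title[The mean-field limit of second-order Riesz flows]{Second-order Riesz flows with vanishing noise: the mean-field limit is Euler, not Vlasov}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $N$ Newtonian particles on $\T^d$, $d=2,3$, interacting through the Riesz potential of exponent $d-1<s<d$, in the mean-field scaling and without cutoff. The Hamiltonian flow is perturbed by $N^{-a}$ times the overdamped Riesz dynamics, with $a$ in an explicit open interval centered at $1/s$. The formal limit is the Vlasov--Riesz equation, and we prove that it is not the true one. For all initial laws of bounded free energy, the velocity distribution instantly becomes a mixture of Maxwellians. For local Maxwellian data, the system converges in modulated free energy, at a polynomial rate, to the isothermal compressible Euler--Riesz system, as long as the solution of the latter is smooth. With friction and near equilibrium, the convergence is uniform in time. To our knowledge, this is the first identification of the large $N$ limit of a second-order Riesz system at positive temperature whose force is not locally integrable. The main new ingredient is an identity that extracts local equilibrium from close encounters, although only a vanishing fraction of the particles takes part in one at any given time.
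\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

\subsection{The problem}
This paper concerns the behavior as $N\to\infty$ of the particle system
\begin{equation}\label{eq:SDE}
\begin{cases}
dx_i=v_i\,dt-\nu\nabla_{x_i}\Hc_N\,dt+\sqrt{2\nu}\,dW_i,\\
dv_i=-\nabla_{x_i}\Hc_N\,dt-\gamma v_i\,dt+\sqrt{2\gamma}\,dW_i',
\end{cases}\qquad i\in\{1,\dots,N\},
\end{equation}
where $z_i=(x_i,v_i)\in\T^d\times\R^d$, the $W_i,W_i'$ are independent Brownian motions, and
\begin{equation}
\Hc_N=\frac12\sum_{i=1}^N|v_i|^2+\Uc_N,\qquad \Uc_N=\frac1{2N}\sum_{i\ne j}\g(x_i-x_j).
\end{equation}
Here $\g$ is the periodic Riesz potential, which behaves like $|x|^{-s}$ at the origin. For $\nu=\gamma=0$, these are Newton's equations in the mean-field scaling. The terms carrying $\nu$ are the first-order gradient dynamics of Chodron de Courcel, Rosenzweig and Serfaty \cite{CRS}, at unit temperature and run at speed $\nu$. We regard them as a vanishing viscosity: $\nu=\nu_N$ will be a negative power of $N$. The friction $\gamma\ge0$ is fixed, and the main case is $\gamma=0$, in which no noise acts on the velocities. The measure $e^{-\Hc_N}$ is invariant for all $\nu,\gamma$.

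Dropping $\nu$ and replacing the empirical measure by a density $f$ leads to the Vlasov--Riesz equation
\begin{equation}\label{eq:vlasov}
\p_tf+v\cdot\nabla_xf-(\nabla\g*\rho)\cdot\nabla_vf=\gamma\div_v(\nabla_vf+vf),\qquad\rho=\int_{\R^d}f\,dv.
\end{equation}
For first-order Riesz flows, the corresponding formal computation is correct up to $s=d$ \cite{Ser,BJW,CRS}. It is also correct for Newton's equations with monokinetic data, where \eqref{eq:vlasov} reduces to a pressureless Euler system; see the appendix of \cite{Ser} by Duerinckx and Serfaty. What happens when the velocities have a spread of order one is a central question of the subject.

The known answers concern weaker singularities. Without noise or cutoff, Hauray and Jabin \cite{HJ} treated forces less singular than $|x|^{-1}$, Jabin and Wang \cite{JW} bounded forces, and Bresch, Duerinckx and Jabin \cite{BDJ} square integrable forces. Duerinckx and Jabin \cite{DJ1,DJ2} recently reached the planar Coulomb force and a range of sub-Coulomb forces in higher dimensions. He and Lin \cite{HL} reached the three-dimensional Coulomb force for short times. With velocity noise, we mention Bresch, Jabin and Soler \cite{BJS}, Feng and Wang \cite{FW} for the Coulomb case in dimension three, and Jiang and Wu \cite{JiW} for $0<s<d-1$. In all of these works the force is locally integrable and the limit is \eqref{eq:vlasov}.

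There is a reason to expect a change at $s=d-1$. Set
\begin{equation}\label{eq:bphi}
b:=N^{-1/s},\qquad\phi:=Nb^d=N^{1-d/s}.
\end{equation}
Two particles at distance $b$ have interaction energy of order one. The fraction of particles with a neighbor this close is about $\phi$, which tends to zero for all $s<d$. But a particle of unit speed has about $Nb^{d-1}=\phi/b$ such encounters per unit time, and this number diverges when $s>d-1$. The threshold was identified on physical grounds by Bobylev, Dukes, Illner and Victory \cite{BDIV} and by Gabrielli, Joyce and Marcos \cite{GJM}.

We determine the limit beyond this threshold, for a polynomial range of $\nu$. It is the isothermal Euler--Riesz system
\begin{equation}\label{eq:euler}
\begin{cases}
\p_t\rho+\div(\rho u)=0,\\
\p_tu+u\cdot\nabla u+\nabla\log\rho+\nabla\g*\rho=-\gamma u.
\end{cases}
\end{equation}
The same potential thus plays two roles. Its tail produces the mean field, while its singularity produces local equilibrium.

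\subsection{The modulated free energy method}
Let $M(v)=(2\pi)^{-d/2}e^{-|v|^2/2}$. To a pair $(\rho,u)$ we associate the local Maxwellian and the peculiar velocity
\begin{equation}\label{eq:maxw}
f(x,v)=\rho(x)M(c),\qquad c=v-u(x).
\end{equation}
Let $f_N$ be the joint law of the particles, $\E$ the corresponding expectation, $X=(x_1,\dots,x_N)$, and $\mu_N=\frac1N\sum_i\delta_{x_i}$. The normalized relative entropy and the modulated energy are
\[
H_N(f_N|f^{\otimes N})=\frac1N\int\log\frac{f_N}{f^{\otimes N}}\,df_N,\qquad
F_N(X,\rho)=\frac12\iint_{x\neq y}\g(x-y)\,d(\mu_N-\rho)^{\otimes2}.
\]
As in Bresch, Jabin and Wang \cite{BJW}, we add them:
\begin{equation}
E_N(f_N,f):=H_N(f_N|f^{\otimes N})+\E F_N(X,\rho).
\end{equation}
Along \eqref{eq:SDE} and \eqref{eq:euler}, the derivative of $E_N$ has two significant terms. One is the variation of $F_N$ along $u$, which is controlled by a functional inequality of \cite{Ser,CRS}. The other has no first-order analogue. It is the kinetic stress
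\begin{equation}\label{eq:stressintro}
\E\big[(c_1\otimes c_1-\I):\nabla u(x_1)\big].
\end{equation}
This term is linear in the deviation from $f$, so the entropy only bounds it by $H_N^{1/2}$, which is useless in Gr\"onwall's lemma. A better bound has to come from the collisions.

\subsection{Main theorems}
Throughout the paper, $d\in\{2,3\}$, $d-1<s<d$, and for some fixed $\delta>0$,
\begin{equation}\label{eq:window}
N^{\delta}\,\frac{b^2}{\phi}\le\nu\le N^{-\delta}\phi.
\end{equation}
For $\nu=N^{-a}$, such a $\delta$ exists if and only if
\[
\frac ds-1<a<1-\frac{d-2}s.
\]
This interval is centered at $1/s$, and it is nonempty precisely when $s>d-1$. Entropy solutions and their free energy $\Fc_N$ are defined in Section~\ref{ssec:entsol}. The law of the solution of \eqref{eq:SDE} is an entropy solution whenever the initial law is symmetric with finite free energy.

\begin{thm}\label{thm:main}
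Assume \eqref{eq:window}. There is $\beta=\beta(d,s,\delta)>0$ with the following property. Let $(\rho,u)$ be a $C^3$ solution of \eqref{eq:euler} on $[0,T)\times\T^d$, $T\le\infty$, with $\rho^t$ a positive probability density. Set
\[
\Lambda^t:=\|\nabla\rho^t\|_{W^{1,\infty}}+\|\nabla u^t\|_{W^{1,\infty}},\qquad
\mathsf K:=\sup_{t<T}\big(\|\log\rho^t\|_{L^\infty}+\|u^t\|_{L^\infty}+\Lambda^t\big),
\]
suppose $\mathsf K<\infty$, and define $f^t$ by \eqref{eq:maxw}. Then every entropy solution with $E_N(f_N^0,f^0)\le1$ satisfies, for all $t<T$,
\begin{equation}\label{eq:main}
H_N\big(f_N^t|(f^t)^{\otimes N}\big)+\E\,|F_N(X^t,\rho^t)|\le C\Big(E_N(f_N^0,f^0)_++N^{-\beta}\Big)\exp\Big(C\int_0^t\Lambda^\tau d\tau\Big),
\end{equation}
where $C$ depends only on $d,s,\delta,\gamma,\mathsf K$.
\end{thm}

\begin{cor}\label{cor:unif}
Assume \eqref{eq:window} and $\gamma>0$. If $\rho^0$ is a probability density and $\|(\rho^0-1,u^0)\|_{H^6}$ is small enough, then \eqref{eq:euler} has a global solution, and for $f_N^0=(f^0)^{\otimes N}$,
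\[
\sup_{t\ge0}H_N\big(f_N^t|(f^t)^{\otimes N}\big)\le CN^{-\beta}.
\]
\end{cor}

The second theorem assumes neither independence nor closeness to a Maxwellian. We write $f_{N;k}$ for the $k$-particle marginal.

\begin{thm}\label{thm:therm}
Assume \eqref{eq:window}, and let $f_N$ be entropy solutions with $\sup_N\Fc_N(f_N^0)<\infty$. For each finite $T>0$, the measures $f_{N;1}^t\,dt$ on $[0,T]\times\T^d\times\R^d$ are tight. Every limit point has the form $M*_v\pi$, for a nonnegative measure $\pi$ on the same space.
\end{thm}

\begin{remark}[Failure of the Vlasov limit]
If $(\rho,u)$ solves \eqref{eq:euler}, then $f$ solves \eqref{eq:vlasov} only up to the source term $f\,(c\otimes c-\I):\nabla u$. This term vanishes only when $u$ is constant in space. Theorem~\ref{thm:therm} gives a more drastic example. For $\gamma=0$, every probability density $f^0(v)\in C_c^\infty$ is a steady solution of \eqref{eq:vlasov}. Yet for particles drawn independently from $f^0$, the limiting velocity distribution has full support on every time interval, however short.
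\end{remark}

\begin{remark}
For $f_N^0=(f^0)^{\otimes N}$ one has $E_N(f_N^0,f^0)\le0$. Superadditivity of the entropy and Pinsker's inequality then turn \eqref{eq:main} into $\|f^t_{N;k}-(f^t)^{\otimes k}\|_{L^1}\le C_t\sqrt{k}\,N^{-\beta/2}$.
\end{remark}

\begin{remark}[What is not proved]
The noise is essential to our argument, and we prove nothing for $\nu=0$. It is also what fixes the temperature, since heat is exchanged during close encounters. Formally this happens at rate $\min(\nu\phi/b^2,\phi/\nu)$, and \eqref{eq:window} says that this rate diverges. We therefore expect both exponents in \eqref{eq:window} to be optimal, with the full Euler--Riesz system, including an energy equation, as the limit for smaller $\nu$. These expectations are heuristic. The restriction to $d\le3$ comes from the treatment of fast particles in \eqref{eq:dim}.
\end{remark}

\begin{remark}
The closest hydrodynamic result is that of Olla, Varadhan and Yau \cite{OVY}, based on Yau's relative entropy method \cite{Yau}. They treat short-range forces at fixed density, with a kinetic energy of bounded gradient and a noise that randomizes the velocities directly. Here the force is singular and long-range, the gas is dilute, the kinetic energy is quadratic, and for $\gamma=0$ the velocities change only through the force. On the other hand, their noise conserves energy, whereas ours does not, so the cubic energy current never appears below. For deterministic hard spheres, Deng, Hani and Ma \cite{DHM} obtain the Euler equations through the Boltzmann equation, with a collision rate that diverges very slowly. Ours is a power of $N$.
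\end{remark}

\subsection{Comments on the proof}
The only a priori regularity we have is a bound of order $1/\nu$ on the Fisher information in the positions, relative to $e^{-\Hc_N}$. It is used twice.

First, an integration by parts replaces the force on particle $k$ by $-\div_{x_k}$, up to a Fisher error. The Liouville operator becomes $\sum_k(v_k-\nabla_{v_k})\cdot\nabla_{x_k}$, which contains no potential. In particular, no scattering problem has to be solved. We apply this operator to an observable carried by pairs at distance $b$. The leading term is $b^{-1}$ times larger than the observable, so its time average must nearly vanish.

Second, the Fisher bound shows that such pairs have the Gibbs profile $e^{-(b/|x|)^s}$, with the same velocity statistics as pairs at a distance slightly larger than $N^{-1/d}$. This is a one-block estimate in the spirit of \cite{GPV}, but for a rare event. As in \cite{RT,HR}, it works because many small balls can have negligible volume and large capacity. Here the total capacity is $Nb^{d-2}=\phi/b^2\gg1/\nu$, up to a logarithm if $d=2$. Since the Gibbs profile is not constant, the two steps together give Stein's characterization of the Gaussian for the velocities. This reverses the logic of \cite{OVY}, where Maxwellian velocities are shown to force Gibbsian positions.

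The main difficulty is that a tiny fraction of exceptional particles could outweigh the fraction $\phi$ of colliding ones. Dense clusters must be cut off, and fast particles then carry a large flux across the cutoff, while only the second moment of the velocity is known. We let a particle of velocity $v$ switch off the observable in a ball of volume proportional to $1+|v|^2$. The kinetic energy pays for the excluded volume, and the flux is small when $d\le3$.

\subsection{Organization of paper}
Section~\ref{sec:prelim} recalls facts about $\g$ and proves existence and relaxation for \eqref{eq:euler}. Section~\ref{sec:ent} introduces entropy solutions and some entropy estimates. The collision identity is proved in Section~\ref{sec:coll}. Theorem~\ref{thm:main} and Corollary~\ref{cor:unif} are proved in Section~\ref{sec:MFE}, and Theorem~\ref{thm:therm} in Section~\ref{sec:therm}. The appendix shows that \eqref{eq:SDE} generates an entropy solution.

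\subsection{Notation}
We write $|x|$ for the distance to the origin in $\T^d=\R^d/\mathbb Z^d$, $\jb v=(1+|v|^2)^{1/2}$, $V=(v_1,\dots,v_N)$, and $Z_\Ac=(z_k)_{k\in\Ac}$. Time is a superscript and is often omitted. The notation $A\lesssim B$ means $A\le CB$ with $C$ independent of $N$ and of time. We fix a smooth $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. We also fix a smooth even probability density $\eta$, supported in the unit ball and positive on $\{|x|\le\frac12\}$, and put $\eta_R=R^{-d}\eta(\cdot/R)$. Unless stated otherwise, $N$ is large.

\section{Periodic Riesz potentials and the limiting equation}\label{sec:prelim}

\subsection{The potential and the modulated energy}
The function $\g$ has mean zero, and its other Fourier coefficients are a positive multiple of $|k|^{s-d}$. It is smooth away from the origin, and it is normalized so that $\g(x)-|x|^{-s}$ is smooth near the origin \cite[Section 2]{CRS}. In particular, $\g\ge-C$ and $|\nabla^n\g(x)|\lesssim|x|^{-s-n}$. For a Lipschitz vector field $u$, let
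\[
k_u(x,y):=(u(x)-u(y))\cdot\nabla\g(x-y),\qquad\text{so that}\quad|k_u(x,y)|\lesssim\|\nabla u\|_{L^\infty}|x-y|^{-s}.
\]
We use the following result of \cite[Remark 5.7 and Proposition 5.8]{CRS}, which sharpens an inequality of \cite{Ser}.

\begin{prop}\label{prop:FI}
There is $C=C(d,s)$ such that for every bounded probability density $\rho$ and every configuration $X$ of distinct points, the quantity $F_N^+:=F_N(X,\rho)+C\|\rho\|_{L^\infty}^{s/d}N^{s/d-1}$ is nonnegative, and
\[
\Big|\iint_{x\ne y}k_u\,d(\mu_N-\rho)^{\otimes2}\Big|\le C\|\nabla u\|_{L^\infty}F_N^+.
\]
\end{prop}

\subsection{Existence and relaxation}
The next statement is a standard energy estimate; compare \cite{CJ,CJu}.

\begin{prop}\label{prop:pde}
Let $\rho^0,u^0\in H^6(\T^d)$, with $\rho^0$ a positive probability density. Then \eqref{eq:euler} has a $C^3$ solution on some time interval. If $\gamma>0$ and $\|(\rho^0-1,u^0)\|_{H^6}$ is small, then the solution is global and $\|(\rho^t-1,u^t)\|_{H^6}$ decays exponentially.
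\end{prop}

\begin{proof}
Put $n=\rho-1$, $n_\alpha=\p^\alpha n$, $u_\alpha=\p^\alpha u$ and $Y=\|(n,u)\|_{H^6}$. As long as $Y$ and $1/\rho$ are bounded, the Moser inequalities give, for $|\alpha|\le6$,
\[
\p_tn_\alpha+\div(n_\alpha u+\rho u_\alpha)=O_{L^2}(Y^2),\qquad
\p_tu_\alpha+u\cdot\nabla u_\alpha+\nabla P_\alpha+\gamma u_\alpha=O_{L^2}(Y^2),
\]
where $P_\alpha=n_\alpha/\rho+\g*n_\alpha$. Multiply the equations by $P_\alpha$ and $\rho u_\alpha$ and integrate. The terms $\int\rho u_\alpha\cdot\nabla P_\alpha$ cancel. The term $\int n_\alpha u\cdot\nabla P_\alpha$ is $O(Y^3)$, because its nonlocal part equals $\frac12\iint k_un_\alpha n_\alpha$ and $|x|^{-s}$ is integrable. Hence $e:=\frac12\sum_{|\alpha|\le6}\int(\rho|u_\alpha|^2+n_\alpha P_\alpha)$, which is comparable to $Y^2$, satisfies
\[
\dot e\le-\gamma\sum_{|\alpha|\le6}\int\rho|u_\alpha|^2+CY^3.
\]
The same bound holds uniformly when $\g$ is convolved with a compactly supported positive definite mollifier. The mollified system is symmetrizable hyperbolic with a smoothing source, so local existence follows by compactness.

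Suppose now that $Y$ is small. Since $\hat\g\ge0$ and $\int n=0$, the quantity $e':=\sum_{|\alpha|\le5}\int u_\alpha\cdot\nabla n_\alpha$ satisfies $\dot e'\le-C^{-1}\|n\|_{H^6}^2+C\|u\|_{H^6}^2+CY^3$. If $\gamma>0$, then $e$ plus a small multiple of $e'$ is comparable to $Y^2$ and has derivative at most $-C^{-1}Y^2+CY^3$. This gives the second assertion.
\end{proof}

\section{Entropy solutions and entropy estimates}\label{sec:ent}

\subsection{Entropy solutions}\label{ssec:entsol}
For a probability density $f_N$ with finite second moment, set
\[
\Fc_N(f_N):=\frac1N\int\log\big(f_Ne^{\Hc_N}\big)\,df_N.
\]
The following definition adapts that of \cite{BJW,CRS}. When $\gamma=0$, everything involving $\xi_k'$ is omitted.

\begin{mydef}\label{def:ent}
An \emph{entropy solution} is a narrowly continuous family $(f_N^t)_{t\ge0}$ of symmetric probability densities with finite second moments, together with vector fields $\xi_k,\xi_k'$, satisfying three conditions. First, for a.e.\ $t$, in the sense of distributions on the set where the positions are distinct,
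\begin{equation}\label{eq:score}
\nabla_{x_k}f_N+f_N\nabla_{x_k}\Uc_N=\xi_kf_N,\qquad\nabla_{v_k}f_N+v_kf_N=\xi_k'f_N.
\end{equation}
Second, with $\Dc:=\nu\E|\xi_1|^2+\gamma\E|\xi_1'|^2$,
\begin{equation}\label{eq:FEineq}
\Fc_N(f_N^t)+\int_0^t\Dc^\tau d\tau\le\Fc_N(f_N^0)<\infty\qquad\text{for all }t\geq 0.
\end{equation}
Third, for every smooth compactly supported $\Psi(t,X,V)$, in time-integrated form,
\begin{equation}\label{eq:weak}
\frac d{dt}\E\Psi=\E\Big[\p_t\Psi+\sum_k(v_k-\nabla_{v_k})\cdot\nabla_{x_k}\Psi\Big]
-\E\sum_k\big[(\xi_k+\gamma\xi_k')\cdot\nabla_{v_k}\Psi+\nu\xi_k\cdot\nabla_{x_k}\Psi\big].
\end{equation}
\end{mydef}

Equation \eqref{eq:weak} is the forward Kolmogorov equation of \eqref{eq:SDE}, with the force eliminated by means of \eqref{eq:score}.

\begin{lemma}\label{lem:exist}
If $f_N^0$ is symmetric and $\Fc_N(f_N^0)<\infty$, then \eqref{eq:SDE} has a unique global strong solution without collisions, and its law is an entropy solution.
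\end{lemma}

The proof is in Appendix~\ref{app}. Since $\g\ge-C$, we have $\Fc_N(f_N)\ge H_N(f_N|M^{\otimes N})-C$. So whenever $\Fc_N(f_N^0)\lesssim1$, \eqref{eq:FEineq} gives
\begin{equation}\label{eq:apriori}
\sup_{t\ge0}\Big(H_N(f_N^t|M^{\otimes N})+\E|v_1^t|^2\Big)+\int_0^\infty\Dc^tdt\lesssim1.
\end{equation}
By truncation and mollification, \eqref{eq:weak} extends to $C^2$ functions that are $O(1+|V|)$ together with their first and second derivatives.

\subsection{Entropy estimates}
In this subsection, $f_N$ is any symmetric law, $f$ is given by \eqref{eq:maxw} with $\rho\lesssim1$, and $h:=H_N(f_N|f^{\otimes N})$. Split $\{2,\dots,N\}$ into two sets whose sizes differ by at most one. We call them the \emph{halves}, and $\Ac$ denotes either of them. For an event $\Bc$ determined by $(x_1,Z_\Ac)$, put
\[
\vol(\Bc):=\E\,\big|\{x\in\T^d:(x,Z_\Ac)\in\Bc\}\big|.
\]

\begin{lemma}\label{lem:ent}
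Let $Y=Y(x_1,Z_\Ac)$ and $n=n(X)$ be bounded by a constant. Let $B(x,v)$ satisfy $|B|\le\jb c^2$ and $\int B(x,v)M(c)\,dv=0$ for all $x$. Then
\begin{align}
\lambda\Pb(\Bc)&\le2h+Ce^\lambda\vol(\Bc)\qquad\text{for all }\lambda>0,\label{eq:e0}\\
\E\big[\jb{c_1}^2|Y|\big]&\lesssim h+\E\int|Y(x,Z_\Ac)|\,dx,\label{eq:e1}\\
\big|\E[B(z_1)Y]\big|&\lesssim h+\E\int Y(x,Z_\Ac)^2dx,\label{eq:e2}\\
\E\big[\jb{c_1}^2\big(|n|+\indic_{|c_1|>\log N}\big)\big]&\lesssim h+\E|n|+N^{-1}.\label{eq:e3}
\end{align}
\end{lemma}

\begin{proof}
Let $h_k$ be the mean entropy, relative to $f$, of the law of $z_{k+1}$ given $z_1,\dots,z_k$. By symmetry and convexity, $h_k$ is nondecreasing, and $\sum_{k<N}h_k=Nh$. Hence $h_k\le2h$ for $k\le N/2$. The Donsker--Varadhan inequality, applied conditionally on $Z_\Ac$, gives
\[
\E\Phi(z_1,Z_\Ac)\le2h+\E\int\big(e^{\Phi(z,Z_\Ac)}-1\big)f(z)\,dz.
\]
We may assume $|Y|,|n|\le1$. The choices $\Phi=\lambda\indic_\Bc$, $\Phi=\frac18\jb c^2|Y|$ and $\Phi=\pm\frac18BY$ give \eqref{eq:e0}--\eqref{eq:e2}. In the last case, the linear term of $e^\Phi-1$ integrates to zero. The choice $\Phi=\frac18\jb c^2\indic_{|c|>\log N}$ gives one part of \eqref{eq:e3}.

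For the other part, note that under $f^{\otimes N}$ the velocities are independent given $X$. So the law of $v_1$ given $X$ has mean entropy at most $h$ relative to $M(\cdot-u(x_1))$. Apply the Donsker--Varadhan inequality to $\frac18\jb{c_1}^2|n|$, conditionally on $X$.
\end{proof}

\begin{lemma}\label{lem:LLN}
Let $0<R<1$, and suppose $|\theta(x,z')|\lesssim R^{-d}(1+|x-x'|/R)^{-s-1}$, where $z'=(x',v')$. Then
\[
\E\int_{\T^d}\min\Big(1,\Big|\frac1{|\Ac|}\sum_{k\in\Ac}\theta(x,z_k)-\int\theta(x,\cdot)f\Big|^2\Big)dx\lesssim h+\frac1{NR^d}.
\]
\end{lemma}

\begin{proof}
Order $\Ac$, and let $\bar f$ be the average over $k\in\Ac$ of the law of $z_k$ given its predecessors in $\Ac$. By convexity, the mean entropy of $\bar f$ relative to $f$ is at most $2h$. The quantity $|\Ac|^{-1}\sum_k\theta(x,z_k)-\int\theta(x,\cdot)\bar f$ is a sum of martingale differences. Its mean square is at most $|\Ac|^{-1}\E\theta(x,z_1)^2$, whose integral in $x$ is $O(1/(NR^d))$.

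Next let $I(x)=\int|\theta(x,\cdot)|(\bar f^{1/2}-f^{1/2})^2$. Since $s+1>d$, Cauchy--Schwarz gives $|\int\theta(x,\cdot)(\bar f-f)|\lesssim I(x)+I(x)^{1/2}$. The truncated square of this term is therefore $O(I(x))$. Finally, $\int I\,dx\lesssim\int(\bar f^{1/2}-f^{1/2})^2$, and the squared Hellinger distance is bounded by the relative entropy.
\end{proof}

\section{The collision identity}\label{sec:coll}
In this section $f_N$ is an entropy solution satisfying \eqref{eq:apriori}.

\subsection{Scales and cutoffs}
Let $\ep>0$. We write $A\lsa B$ if $A\lesssim N^{C\ep}B$, where the $C$ in the exponent depends only on $d,s$. Recall that $\phi$ is a negative power of $N$. We fix $\ep=\ep(d,s,\delta)$ so small that each of the finitely many quantities below that is $\lsa\phi^{1/6}+N^{-\delta/2}$ is $O(N^{-\ep})$. Define
\[
\ell=N^{-\frac1d-\ep},\quad R=N^{-\frac1d+\ep},\quad r(v)=\ell\jb v^{2/d},\quad V_1=N^{d\ep},\quad V_*=\phi^{-1/2}N^{(d+1)\ep}.
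\]
Then $b\ll\ell\ll R$, and $r(v)\ge R$ when $|v|\ge V_1$. Since $b/\ell=\phi^{1/d}N^\ep$ and $d\le3$,
\begin{equation}\label{eq:dim}
V_*^{1-2/d}\,\frac b\ell\lsa\phi^{\frac2d-\frac12}\le\phi^{1/6},\qquad\Big(\frac b\ell\Big)^{1/2}\lsa\phi^{1/6}.
\end{equation}

Let $\mathsf d(x)^2=\pi^{-2}\sum_{l=1}^d\sin^2(\pi x^l)$, a smooth substitute for $|x|^2$. Put
\[
w_r(x)=3\Big(\frac{10}{1+\mathsf d(x)^2/r^2}\Big)^{\frac{s+1}2},\qquad m(v)=\Big(\frac2{1+|v|^2}\Big)^{1/\ep}.
\]
Then $w_r$ increases with $r$, $w_r\ge3$ on $\{|x|\le3r\}$, and $\int w_r\lesssim r^d$. Also $m\ge1$ on the unit ball. For a constant $K\ge1$, on which implicit constants may depend, define $\omega=\omega'+\omega''$ by
\[
\omega'(x,v)=m(v/V_*)\,w_{r(v)}(x),\qquad\omega''(x,v)=\frac{m(v/V_1)\,w_R(x)}{KNR^d}.
\]
The first weight detects a nearby particle, at a range that grows with its speed. The second detects a high density at scale $R$. With $\omega^\sharp:=\omega'/r(v)+\omega''/R$, we have
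\begin{equation}\label{eq:omder}
|\nabla_v\omega|\lesssim\frac\omega{\jb v},\qquad|\nabla_x\omega|+|\nabla_x\nabla_v\omega|\lesssim\omega^\sharp,\qquad
\jb v\,\omega^\sharp\lsa\frac{\phi^{1/6}}b\Big(\omega+\frac1N\Big).
\end{equation}
The first two bounds follow by differentiation. For the part $\omega'$ of the third, use \eqref{eq:dim} when $|v|\le N^\ep V_*$. Otherwise use in addition $(|v|/V_*)\,m(v/V_*)\lesssim1/N$. The part $\omega''$ is treated in the same way, with $V_1$ in place of $V_*$.

For $i\ne j$, set
\[
S_{ij}=\sum_{k\ne i,j}\omega(x_i-x_k,v_k),\qquad T_{ij}=\sum_{k\ne i,j}\indic_{|v_k|>V_*}w_R(x_i-x_k),\qquad G_{ij}=\{S_{ij}\le2,\ T_{ij}\le1\}.
\]
None of these depends on $v_i$ or $z_j$. On $G_{ij}$, the particles $k\neq i,j$ satisfy
\begin{equation}\label{eq:G}
\min_k|x_i-x_k|>3\ell,\qquad\sum_kw_\ell(x_i-x_k)\le3,\qquad\#\{k:|x_i-x_k|\le3R\}\le KNR^d.
\end{equation}
For the last bound, note that a particle within distance $3R$ and of speed at least $V_1$ would contribute at least $3$ to $S_{ij}$ or $T_{ij}$. A slower one contributes at least $3/(KNR^d)$ to $S_{ij}$.

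The pairs that our observable will see are
\[
\Pc=\big\{(i,j):\ b\le|x_i-x_j|\le2b,\ \ |v_i|,|v_j|\le3\log N,\ \ S_{ij}\le2\big\}.
\]
If $(i,j)\in\Pc$, no other particle of speed at most $V_*$ lies within $3\ell$ of $x_i$. Thus distinct unordered pairs are disjoint and at least $2\ell$ apart. It follows that
\begin{equation}\label{eq:pack}
\#\Pc\le N,\qquad\sup_x\sum_{(i,j)\in\Pc}w_r(x_i-x)\lesssim(r/\ell)^d\quad\text{for }r\ge\ell.
\end{equation}
In particular, by \eqref{eq:apriori},
\begin{equation}\label{eq:ultra}
\E\#\{(i,j)\in\Pc:G_{ij}\text{ fails}\}\le\E\sum_{(i,j)\in\Pc}T_{ij}\lesssim(R/\ell)^dNV_*^{-2}=N^{-2\ep}N\phi.
\end{equation}

\subsection{Replacement of close pairs}
Let $\iota_j$ be the indicator that $|x_j-x_k|\ge2\ell$ for all $k\ne j$.

\begin{prop}\label{prop:repl}
Let $\vartheta$ be supported in $\{1\le|y|\le2\}$, with $|\vartheta|\le1$, and put $\bar\vartheta=\int\vartheta(y)e^{-|y|^{-s}}dy$. Let $A(X,V)$ be independent of $x_2$, with $|A|\le\indic_{G_{12}}$. Then for a.e.\ time,
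\begin{equation}\label{eq:repl}
\Big|\E\Big[A\,b^{-d}\vartheta\Big(\frac{x_1-x_2}b\Big)\Big]-\bar\vartheta\,\E\big[A\,\eta_R(x_1-x_2)\iota_2\big]\Big|\lesssim N^{-\ep}(1+\Dc).
\end{equation}
Moreover,
\begin{equation}\label{eq:count}
\E\#\Pc\lesssim N\phi\,(1+\Dc).
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: freezing the other variables.} Fix all variables except $x_2$, in such a way that $G_{12}$ holds. Let $p(x)$ be $f_N$ as a function of $x=x_2-x_1$. We call the points $x_k-x_1$, $k\ge3$, obstacles. Up to an additive constant, $\Uc_N=(b/|x|)^s+W(x)$, where
\[
W(x)=\frac{\g(x)-|x|^{-s}}N+\frac1N\sum_{k\ge3}\big(\g(x_1+x-x_k)-\g(x_1-x_k)\big).
\]
Let $O$ be the set of points with $b<|x|<2R$ at distance more than $\sqrt{b\ell}$ from every obstacle. We bound the obstacles within distance $3R$ one by one, and the others by the mean value theorem. Since $1/N=b^s$ and $s>1$, \eqref{eq:G} and \eqref{eq:dim} give
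\begin{equation}\label{eq:W}
\sup_O|W|\lesssim NR^d\Big(\frac b\ell\Big)^{s/2}+\frac R\ell\Big(\frac b\ell\Big)^s\lsa\phi^{1/6}.
\end{equation}
Define $\Upsilon\ge0$ by $p=\Upsilon^2e^{-(b/|x|)^s-W}$. For almost all values of the frozen variables, \eqref{eq:score} gives $\nabla\Upsilon=\frac12\xi_2\Upsilon$ on $O$. Therefore
\[
b^{2-d}\int_O|\nabla\Upsilon|^2\lesssim D:=b^{2-d}\int_{|x|\le2R}|\xi_2|^2p\,dx.
\]

\emph{Step 2: from scale $b$ to scale $R$.} The annulus $\{b<|x|<2b\}$ is connected and contained in $O$. If $\bar\Upsilon$ is the mean of $\Upsilon$ over it, Poincar\'e's inequality gives
\begin{equation}\label{eq:P1}
b^{-d}\int_{b<|x|<2b}|\Upsilon-\bar\Upsilon|^2\lesssim D.
\end{equation}
Call a unit vector $e$ \emph{free} if $\{re:b<r<2R\}\subset O$, and let $O'$ be the union of these segments. By \eqref{eq:G}, the directions that are not free have measure $\lesssim NR^d(b/\ell)^{(d-1)/2}\lsa\phi^{1/6}$. For a.e.\ free $e$ and all $r,r'\in(b,2R)$,
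\[
|\Upsilon(re)-\Upsilon(r'e)|^2\le\int_b^{2R}\frac{dl}{l^{d-1}}\int_b^{2R}|\nabla\Upsilon(le)|^2l^{d-1}dl\lsa b^{2-d}\int_b^{2R}|\nabla\Upsilon(le)|^2l^{d-1}dl.
\]
Average over $r'\in(b,2b)$, integrate in $e$ and $r$, and use \eqref{eq:P1}. This gives $R^{-d}\int_{O'}|\Upsilon-\bar\Upsilon|^2\lsa D$.

Now cover $\{|x|\le R,\ \iota_2=1\}$ by $\lsa1$ balls of radius $\ell$ centered in this set. Each ball lies in $O$. Its part outside $O'$ has volume $\lsa\phi^{1/6}\ell^d$, so at least half of it lies in $O'$. Poincar\'e's inequality on each ball, together with $\ell^2R^{-d}\le b^{2-d}$, yields
\begin{equation}\label{eq:P2}
\int\eta_R\,\iota_2\,|\Upsilon-\bar\Upsilon|^2dx\lsa D.
\end{equation}

Let $J=\int\eta_R\iota_2p\,dx$. By \eqref{eq:G}, $\int\eta_R\iota_2\,dx=1+O(N\ell^d)$. Where $\iota_2=1$, we have $(b/|x|)^s\lesssim N^{-\ep}$. We combine these facts with \eqref{eq:W}--\eqref{eq:P2} and the inequality $|\Upsilon^2-\bar\Upsilon^2|\le N^{-\ep}\bar\Upsilon^2+2N^\ep|\Upsilon-\bar\Upsilon|^2$ to get
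\[
\big|J-\bar\Upsilon^2\big|+\Big|\int b^{-d}\vartheta(-x/b)\,p\,dx-\bar\vartheta\,\bar\Upsilon^2\Big|\lesssim N^{-\ep}\bar\Upsilon^2+N^{C\ep}D.
\]
Eliminating $\bar\Upsilon$, we obtain
\begin{equation}\label{eq:slice}
\Big|\int b^{-d}\vartheta(-x/b)\,p\,dx-\bar\vartheta J\Big|\lesssim N^{-\ep}J+N^{C\ep}D.
\end{equation}

\emph{Step 3: integration.} Multiply \eqref{eq:slice} by $|A|$ and integrate over the frozen variables. If $G_{1j}$ holds for some $j$, then $O(NR^d)$ particles lie within $R$ of $x_1$. By symmetry, $J$ therefore contributes
\begin{equation}\label{eq:Jbd}
\E\big[\indic_{G_{12}}\eta_R(x_1-x_2)\iota_2\big]\le\frac1{N-1}\E\sum_{j\ne1}\indic_{G_{1j}}\eta_R(x_1-x_j)\lesssim1.
\end{equation}
The points $x_i$ for which $G_{i2}$ holds are $3\ell$-separated. So $D$ contributes
\[
\frac{b^{2-d}}{N-1}\E\Big[|\xi_2|^2\sum_{i\ne2}\indic_{G_{i2}}\indic_{|x_i-x_2|\le2R}\Big]\lsa\frac{b^2}\phi\E|\xi_2|^2\le N^{-\delta}\Dc,
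\]
by the lower bound in \eqref{eq:window}. This proves \eqref{eq:repl}. For \eqref{eq:count}, take $A=\indic_{G_{12}}$ and $\vartheta=\indic_{1\le|y|\le2}$, and use \eqref{eq:Jbd} and \eqref{eq:ultra}.
\end{proof}

\subsection{Testing the equation on close pairs}
Fix $q\in C_c^\infty(\R^d;\R^n)$ and define the local averages
\[
y_{ij}=\frac1N\sum_{k\ne i,j}\eta_R(x_i-x_k)\,q(v_k).
\]
They will be needed only for Theorem~\ref{thm:therm}. Let $\Xi(t,x,v,v_*,y)$ be a $C^2$ function with values in $\R^d$. We call it \emph{admissible with bound} $\lambda^t$ if the following two conditions hold.
\begin{itemize}
\item It vanishes unless $|v|,|v_*|\le3\log N$.
\item Its derivatives of order at most two that involve at most one derivative in $(t,x)$, including $\Xi$ itself, are bounded by $\lambda^t\log N$.
\end{itemize}
Put
\[
\Qc\Xi=(v-v_*)\cdot\Xi-\div_v\Xi+\div_{v_*}\Xi.
\]
A subscript $ij$ on such a function means evaluation at $(t,x_i,v_i,v_j,y_{ij})$.

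\begin{prop}[Collision identity]\label{prop:coll}
If $\Xi$ is admissible on $[0,t]$, then
\[
\Big|\int_0^t\E\Big[\chi(S_{12})\indic_{G_{12}}\iota_2\,\eta_R(x_1-x_2)\,(\Qc\Xi)_{12}\Big]d\tau\Big|\lesssim N^{-\ep/2}\Big(\sup_{[0,t]}\lambda+\int_0^t\lambda^\tau d\tau\Big).
\]
\end{prop}

\begin{proof}
Let $\zeta(y)=y\,\zeta_0(|y|)$, with $\zeta_0\in C_c^\infty((1,2))$. By symmetry and integration by parts,
\[
\int\p_l\zeta_{l'}\,e^{-|y|^{-s}}dy=-\delta_{ll'}\,\frac sd\int\zeta_0(|y|)\,|y|^{-s}e^{-|y|^{-s}}dy.
\]
We choose $\zeta_0$ so that this equals $\delta_{ll'}$, and apply \eqref{eq:weak} to
\[
\Psi=\frac b{N\phi}\sum_{i\ne j}\chi(S_{ij})\,\zeta\Big(\frac{x_i-x_j}b\Big)\cdot\Xi_{ij}.
\]
Only pairs in $\Pc$ contribute to $\Psi$ and its derivatives. The summand $N^{-1}\eta_R(x)q(v)$ of $y_{ij}$ obeys the first two bounds of \eqref{eq:omder}, with the same right-hand sides. So derivatives of $y_{ij}$ are estimated exactly like those of $S_{ij}$.

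\emph{Boundary terms.} Condition \eqref{eq:window} implies $b/\phi\le N^{-\delta}$. As $\#\Pc\le N$, we get $|\Psi|\lsa N^{-\delta}\lambda$.

\emph{The main term.} In the first expectation of \eqref{eq:weak}, collect the terms in which the position derivative falls on $\zeta$. By symmetry, their sum is $1-1/N$ times
\[
\sum_{l,l'}\E\Big[b^{-d}\p_l\zeta_{l'}\Big(\frac{x_1-x_2}b\Big)\chi(S_{12})\,(Q_{ll'})_{12}\Big],\qquad Q_{ll'}=\big(v^l-v_*^l-\p_{v^l}+\p_{v_*^l}\big)\Xi_{l'}.
\]
The factor $\chi(S_{12})(Q_{ll'})_{12}$ is independent of $x_2$ and is $O(\lambda\log^2N)$. We insert $\indic_{G_{12}}$ using \eqref{eq:ultra} and apply \eqref{eq:repl}. Since $\sum_lQ_{ll}=\Qc\Xi$, the main term equals the expectation in the statement, up to $O(\lambda N^{-\ep}(\log N)^2(1+\Dc))$.

\emph{The other transport terms.} In the rest of the first expectation, a derivative falls on the explicit dependence of $\Xi$ on $(t,x_i)$, or a position derivative falls on $S_{ij}$ or $y_{ij}$. By \eqref{eq:omder} and $S_{ij}\le2$, a pair $(i,j)\in\Pc$ contributes
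\[
\lsa\frac{b\lambda}{N\phi}\Big(1+\sum_{k\ne i,j}\jb{v_k}\,\omega^\sharp(x_i-x_k,v_k)\Big)\lsa\frac{\lambda\,\phi^{1/6}}{N\phi}.
\]
By \eqref{eq:count}, the total is $\lsa\lambda\phi^{1/6}(1+\Dc)$.

\emph{The Fisher terms.} For fixed $k$, let $\sum^{(k)}$ denote the sum over pairs $(i,j)\in\Pc$ not containing $k$, with weights evaluated at $(x_i-x_k,v_k)$. By \eqref{eq:pack},
\[
\textstyle\sum^{(k)}\omega'\lesssim m(v_k/V_*)\jb{v_k}^2,\qquad\sum^{(k)}\omega''\lsa1.
\]
By \eqref{eq:dim}, we also have $m(v/V_*)\jb v^2r(v)^{-2}\lesssim V_*^{2-4/d}\ell^{-2}\lsa b^{-2}$. Hence
\[
\textstyle\Big(\jb{v_k}^{-1}\sum^{(k)}\omega\Big)^2+b^2\Big(\sum^{(k)}\omega^\sharp\Big)^2\lsa\sum^{(k)}\omega.
\]
The sum over $k$ of the right-hand side is $\sum_\Pc S_{ij}\le2\#\Pc$. Moreover, each $k$ belongs to at most two pairs of $\Pc$. Therefore
\[
\sum_k\big(|\nabla_{v_k}\Psi|^2+b^2|\nabla_{x_k}\Psi|^2\big)\lsa\Big(\frac{b\lambda}{N\phi}\Big)^2\#\Pc.
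\]
By Cauchy--Schwarz and \eqref{eq:count}, the second expectation in \eqref{eq:weak} is in absolute value
\[
\lsa\lambda\Big(\frac{b^2}{\phi\nu}+\frac{\gamma b^2}\phi+\frac\nu\phi\Big)^{1/2}\Dc^{1/2}(1+\Dc)^{1/2}\lesssim\lambda N^{-\delta/2}(1+\Dc).
\]
Here both sides of \eqref{eq:window} are used.

Every error term is thus $O(\lambda N^{-\ep/2}(1+\Dc))$. We integrate in time and use \eqref{eq:apriori}.
\end{proof}

\subsection{Removing the cutoffs}
For each half $\Ac$, define the events
\begin{align*}
\Bc'_\Ac&=\Big\{\sum_{k\in\Ac}\big(\omega'(x_1-x_k,v_k)+\indic_{|v_k|>V_*}w_R(x_1-x_k)\big)>\tfrac14\Big\},\\
\Bc''_\Ac&=\Big\{\sum_{k\in\Ac}\omega''(x_1-x_k,v_k)>\tfrac14\Big\}.
\end{align*}
Let $\Cc$ be the union of these four events. By Markov's inequality in $x$ and \eqref{eq:apriori},
\begin{equation}\label{eq:vol}
\vol(\Bc'_\Ac)\lesssim N\ell^d\,\E\jb{v_1}^2+NR^dV_*^{-2}\lesssim N^{-\ep},\qquad\vol(\Bc''_\Ac)\le C_0/K,
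\end{equation}
with $C_0$ independent of $K$. Set
\[
\varpi_j=\frac{\eta_R(x_1-x_j)}{N-1},\qquad a_j=\chi(S_{1j})\indic_{G_{1j}}\iota_j,\qquad
n(X)=\indic_{\mathcal R}\sum_{j\ne1}\varpi_j(1-\iota_j),
\]
where $\mathcal R$ is the event that at most $2KNR^d$ particles lie within $3R$ of $x_1$. By symmetry, the expectation in Proposition~\ref{prop:coll} equals $\E\sum_j\varpi_ja_j(\Qc\Xi)_{1j}$.

\begin{lemma}\label{lem:clean}
We have $\sum_j\varpi_ja_j\lesssim1$, $0\le n\lesssim1$ and $\E n\lesssim\sum_\Ac\Pb(\Bc_\Ac')$. Outside $\Cc$, we have $\sum_j\varpi_j\lesssim1$ and $\sum_j\varpi_j(1-a_j)=n$.
\end{lemma}

\begin{proof}
By \eqref{eq:G}, each $G_{1j}$ implies $\mathcal R$, and $\sum_j\varpi_j\lesssim1$ on $\mathcal R$. Outside $\Cc$, we have $S_{1j}\le1$ and $T_{1j}\le1$, so $G_{1j}$ holds and $a_j=\iota_j$ for every $j$. This proves everything except the bound on $\E n$.

Let $\mathcal R_i$ be the event $\mathcal R$ with $x_i$ in place of $x_1$. By symmetry,
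\[
\E n=\E\Big[(1-\iota_1)\frac1{N-1}\sum_{i\ne1}\indic_{\mathcal R_i}\eta_R(x_i-x_1)\Big].
\]
If one term of the sum is nonzero, then at most $2KNR^d$ particles lie within $R$ of $x_1$. Hence $\E n\lesssim\Pb(\iota_1=0)$. Finally, $\iota_1=0$ implies one of the two events $\Bc'_\Ac$.
\end{proof}

\section{The modulated free energy approach}\label{sec:MFE}
We now adopt the assumptions of Theorem~\ref{thm:main}. Implicit constants may depend on $\mathsf K$. We write $h^t=H_N(f_N^t|(f^t)^{\otimes N})$ and $E_N^t=E_N(f_N^t,f^t)$.

\subsection{The modulated free energy inequality}
Put $\Pi=\log\rho+\g*\rho$ and $\psi=-u\cdot v+\frac12|u|^2-\Pi$. Expanding the definitions gives
\begin{equation}\label{eq:split}
E_N=\Fc_N(f_N)+\E\psi(z_1)+\frac12\int\rho\,\g*\rho+\frac d2\log(2\pi).
\end{equation}
By Proposition~\ref{prop:FI}, the assumption $E_N^0\le1$ gives $h^0\lesssim1$, and hence $\E|v_1^0|^2\lesssim1$. Thus $\Fc_N(f_N^0)\lesssim1$, so \eqref{eq:apriori} holds and $E_N^t\lesssim1$ for all $t$ and $N$.

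\begin{prop}\label{prop:MFE}
For $t<T$,
\[
E_N^t\le E_N^0+\int_0^t\E\Big[\frac12\iint_{x\ne y}k_u\,d(\mu_N-\rho)^{\otimes2}-(c_1\otimes c_1-\I):\nabla u(x_1)\Big]d\tau+C\nu\int_0^t\Lambda^\tau d\tau.
\]
\end{prop}

\begin{proof}
Since $\nabla_v\psi=-u$, equation \eqref{eq:weak} reads
\[
\frac d{dt}\E\psi=\E\big[(\p_t+v\cdot\nabla_x)\psi\big]+\E[\div u+\xi_1\cdot u]+\gamma\E[\xi_1'\cdot u]-\nu\E[\xi_1\cdot\nabla_x\psi],
\]
with all functions evaluated at $z_1$. The system \eqref{eq:euler} gives
\[
(\p_t+v\cdot\nabla_x)\psi=\gamma\,c\cdot u-(c\otimes c-\I):\nabla u-\int k_u(x,y)\rho(y)\,dy,\qquad
\frac d{dt}\frac12\int\rho\,\g*\rho=\frac12\iint k_u\,d\rho^{\otimes2}.
\]

Next, test the first identity of \eqref{eq:score} against $u(x_k)\chi(\Uc_N/L)$ and sum over $k$. The expression
\[
\sum_ku(x_k)\cdot\nabla_{x_k}\Uc_N=\frac N2\iint_{x\ne y}k_u\,d\mu_N^{\otimes2}
\]
is $O(|\Uc_N|+N)$, which is integrable. So we may let $L\to\infty$, and we obtain
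\[
\E[\div u+\xi_1\cdot u]=\frac12\E\iint_{x\ne y}k_u\,d\mu_N^{\otimes2}.
\]
The three terms containing $k_u$ add up to the one in the statement.

The second identity of \eqref{eq:score} gives $\E[\xi_1'\cdot u]=\E[v_1\cdot u]$. Together with the dissipation in \eqref{eq:FEineq}, the terms containing $\gamma$ therefore sum to $-\gamma\E|\xi_1'-u|^2\le0$. Those containing $\nu$ sum to
\[
-\nu\E|\xi_1|^2-\nu\E[\xi_1\cdot\nabla_x\psi]\le\frac\nu4\E|\nabla_x\psi|^2\lesssim\nu\Lambda,
\]
because $|\nabla_x\psi|\lesssim\Lambda\jb c$. The claim follows from \eqref{eq:split}.
\end{proof}

\subsection{The kinetic stress}

\begin{prop}\label{prop:stress}
For $t<T$,
\[
\Big|\int_0^t\E\big[(c_1\otimes c_1-\I):\nabla u(x_1)\big]d\tau\Big|\lesssim N^{-\ep/2}+\int_0^t\Lambda^\tau\big(h^\tau+N^{-\ep/2}\big)d\tau.
\]
\end{prop}

\begin{proof}
\emph{Step 1: the cost of the cutoffs.} Apply Lemma~\ref{lem:LLN} to $\theta=R^{-d}w_R(x-x')$, whose mean under $f$ is bounded. We fix $K$ so large that on $\Bc''_\Ac$ the empirical average of $\theta(x_1,\cdot)$ exceeds this mean by at least one. Then $\vol(\Bc_\Ac'')\lesssim h+N^{-\ep}$. With \eqref{eq:vol}, \eqref{eq:e1}, \eqref{eq:e3} and Lemma~\ref{lem:clean}, this gives
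\begin{equation}\label{eq:cost}
\E\Big[\jb{c_1}^2\big(\indic_\Cc+n+\indic_{|c_1|>\log N}\big)\Big]\lesssim h+N^{-\ep}.
\end{equation}

\emph{Step 2: the observable.} Fix $\kappa\in C_c^\infty(\R^d)$ with $\int\kappa M=1$, and let $\kappa^\dagger(v)=v\kappa(v)-\nabla\kappa(v)$. Then $\int\kappa^\dagger M=0$. Set
\[
\Omega=\chi\Big(\frac{|c|}{\log N}\Big)(c\cdot\nabla)u,\qquad B=c\cdot\Omega-\div_v\Omega,\qquad\Xi=\frac{\kappa(v_*-u(x))}{\rho(x)}\,\Omega(t,x,v).
\]
For each $x$, both $\Omega$ and $B$ have mean zero against $M(c)\,dv$. They are $O(\Lambda\jb c^2)$, and
\begin{equation}\label{eq:Bstress}
B=(c\otimes c-\I):\nabla u\qquad\text{when }|c|\le\log N.
\end{equation}
Equation \eqref{eq:euler} gives $|\p_t\nabla u|\lesssim\Lambda$ and $|\p_tu|+|\p_t\rho|\lesssim1$. So $\Xi$ is admissible with bound $C\Lambda^t$. Writing $c_*=v_*-u(x)$, we find
\[
\Qc\Xi=\rho^{-1}\big(\kappa(c_*)B-\kappa^\dagger(c_*)\cdot\Omega\big).
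\]
Consequently,
\begin{equation}\label{eq:expand}
\sum_{j\ne1}\varpi_j(\Qc\Xi)_{1j}=B(z_1)+\sum_\Ac\frac{|\Ac|}{N-1}\Big(B(z_1)Y_\Ac(x_1)-\Omega(z_1)\cdot Y_\Ac^\dagger(x_1)\Big),
\end{equation}
where
\[
Y_\Ac(x)=\frac1{|\Ac|}\sum_{j\in\Ac}\frac{\eta_R(x-x_j)\kappa(v_j-u(x))}{\rho(x)}-1,\qquad
Y^\dagger_\Ac(x)=\frac1{|\Ac|}\sum_{j\in\Ac}\frac{\eta_R(x-x_j)\kappa^\dagger(v_j-u(x))}{\rho(x)}.
\]

\emph{Step 3: the quadratic remainder.} By Lemma~\ref{lem:clean}, the values $Y_\Ac(x_1)$ and $Y_\Ac^\dagger(x_1)$ are bounded by a constant outside $\Cc$. Let $\tilde Y_\Ac,\tilde Y_\Ac^\dagger$ be their componentwise truncations at this constant. Under $f^{\otimes N}$, the means of $Y_\Ac(x)$ and $Y_\Ac^\dagger(x)$ are $O(R)$. So Lemma~\ref{lem:LLN} and \eqref{eq:e2} give
\begin{equation}\label{eq:quad}
\big|\E[B\tilde Y_\Ac]\big|+\big|\E[\Omega\cdot\tilde Y^\dagger_\Ac]\big|\lesssim\Lambda\big(h+N^{-\ep}\big).
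\end{equation}
Again by Lemma~\ref{lem:clean}, the sum $\sum_j\varpi_ja_j(\Qc\Xi)_{1j}$ differs from the truncated right-hand side of \eqref{eq:expand} by $O(\Lambda\jb{c_1}^2(\indic_\Cc+n))$. Using \eqref{eq:cost}, \eqref{eq:Bstress} and \eqref{eq:quad}, we conclude that
\[
\E\sum_{j\ne1}\varpi_ja_j(\Qc\Xi)_{1j}=\E\big[(c_1\otimes c_1-\I):\nabla u(x_1)\big]+O\big(\Lambda(h+N^{-\ep})\big).
\]
Proposition~\ref{prop:coll} bounds the time integral of the left-hand side.
\end{proof}

\subsection{Conclusion of Gr\"onwall argument}
Let $\Ec^t=E_N^t+\mathsf CN^{s/d-1}$, with $\mathsf C$ large in terms of $d,s,\mathsf K$. By Proposition~\ref{prop:FI},
\[
h^t+\E|F_N|\lesssim\Ec^t,\qquad\E\Big|\iint_{x\ne y}k_u\,d(\mu_N-\rho)^{\otimes2}\Big|\lesssim\Lambda^t\Ec^t.
\]
Set $\beta=\min(\ep/2,\,1-s/d,\,\delta)$, so that $\nu\le N^{-\beta}$. Propositions~\ref{prop:MFE} and~\ref{prop:stress} give
\[
\Ec^t+N^{-\beta}\le\Ec^0+CN^{-\beta}+C\int_0^t\Lambda^\tau\big(\Ec^\tau+N^{-\beta}\big)d\tau.
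\]
Gr\"onwall's lemma proves \eqref{eq:main} for large $N$. For the remaining $N$, it follows from $\Ec^t\lesssim1$. This completes the proof of Theorem~\ref{thm:main}.

For Corollary~\ref{cor:unif}, Proposition~\ref{prop:pde} gives $T=\infty$, $\mathsf K<\infty$ and $\int_0^\infty\Lambda^tdt<\infty$. Moreover, $E_N^0=-\frac1{2N}\int\rho^0\,\g*\rho^0\le0$. \qed

\section{Application to general initial data}\label{sec:therm}
We prove Theorem~\ref{thm:therm}. Tightness follows from \eqref{eq:apriori}. Pass to a subsequence along which $f_{N;1}^tdt$ converges to a measure $\bar f$. We use Lemma~\ref{lem:ent} with $\rho=1$ and $u=0$, so that $h\lesssim1$. By \eqref{eq:e0}, $\Pb(\Bc)\to0$ as $\vol(\Bc)\to0$, uniformly in $N$ and $t$. Hence \eqref{eq:vol} and Lemma~\ref{lem:clean} give
\begin{equation}\label{eq:soft}
\lim_{K\to\infty}\limsup_{N\to\infty}\sup_t\Pb(\Cc)=0,\qquad\lim_{N\to\infty}\sup_t\E n=0\quad\text{for each }K.
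\end{equation}

Fix $L\ge1$. Let $\kappa(v)=\chi(|v|/L)$, $\kappa^\dagger=v\kappa-\nabla\kappa$ and $\tilde\kappa(v)=\chi(|v|/(2L))$. Take $q=(\kappa,\kappa^\dagger,\tilde\kappa)$, and set
\[
y=(\alpha,\alpha^\dagger,\tilde\alpha)=\frac1N\sum_{k\ne1}\eta_R(x_1-x_k)\,q(v_k).
\]
Then $|y-y_{1j}|\lesssim1/(NR^d)$ for every $j$. Markov's inequality in $x$ and \eqref{eq:e0}, applied to each half, show that the laws of $y$ are tight. Let $t$ be uniform on $[0,T]$. Along a further subsequence, the law of $(t,x_1,v_1,y)$ converges to a probability measure $\Pb_L$.

Take $\Theta(t,x,y)$ and $\Omega(v)$ smooth and compactly supported, and put $\Xi=\Theta\,\kappa(v_*)\,\Omega(v)$. Then
\[
\Qc\Xi=\Theta\,\big(\kappa(v_*)(v\cdot\Omega-\div\Omega)-\kappa^\dagger(v_*)\cdot\Omega\big).
\]
We have $\kappa+|\kappa^\dagger|\lesssim\tilde\kappa$, and $\tilde\alpha$ is bounded whenever some $\Theta(t,x_1,y_{1j})$ is nonzero. So $\sum_j\varpi_j|(\Qc\Xi)_{1j}|$ is bounded by a constant independent of $K$. By Lemma~\ref{lem:clean},
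\[
\sum_{j\ne1}\varpi_ja_j(\Qc\Xi)_{1j}=\Theta(t,x_1,y)\big(\alpha\,(v_1\cdot\Omega-\div\Omega)-\alpha^\dagger\cdot\Omega\big)+O(\indic_\Cc+n)+o(1),
\]
where the constant in the $O$ term is also independent of $K$. Apply Proposition~\ref{prop:coll}, let $N\to\infty$ and then $K\to\infty$, and use \eqref{eq:soft}. This gives
\[
\int\Theta(t,x,y)\big(\alpha\,(v\cdot\Omega(v)-\div\Omega(v))-\alpha^\dagger\cdot\Omega(v)\big)\,d\Pb_L=0.
\]
Thus, on $\{\alpha>0\}$, the conditional law $p$ of $v$ given $(t,x,y)$ solves $\nabla p+(v-\alpha^\dagger/\alpha)p=0$ in the sense of distributions. It follows that $p=M(\cdot-\alpha^\dagger/\alpha)$.

It remains to bound $\Pb_L(\alpha=0)$. Partition $\T^d$ into $O(R^{-d})$ cubes of diameter at most $R/2$. If $|v_1|\le L$ and $\alpha<\alpha_0$, then the cube of $x_1$ contains at most $1+C\alpha_0NR^d$ particles of speed at most $L$. All such cubes together contain $O(R^{-d}+\alpha_0N)$ of these particles. By symmetry and \eqref{eq:apriori},
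\[
\Pb(\alpha<\alpha_0)\le C\big(\alpha_0+(NR^d)^{-1}+L^{-2}\big),
\]
with $C$ independent of $L$. Hence $\Pb_L(\alpha=0)\le CL^{-2}$.

We have shown that $\bar f$ is within $CTL^{-2}$ in total variation of a measure $M*_v\pi_L\le\bar f$. Since $\bar f$ has finite second moment, the measures $\pi_L$ are tight. Any limit point $\pi$ as $L\to\infty$ satisfies $\bar f=M*_v\pi$. \qed

\appendix
\section{Proof of Lemma \ref{lem:exist}}\label{app}
Here $N\ge2$ is fixed, and constants may depend on it. Let $r=\min_{i\ne j}|x_i-x_j|$. We claim that $|\nabla\Uc_N|\ge C^{-1}r^{-s-1}$ for small $r$. If not, take a sequence of counterexamples and rescale by $1/r$ around a closest pair. The particles that remain at bounded distance converge, along a subsequence, to a critical point of the Euclidean Riesz energy with at least two points. This is impossible, since dilation strictly decreases that energy at first order.

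As $|\Delta\Uc_N|\le Cr^{-s-2}$, the generator $\mathcal L$ of \eqref{eq:SDE} satisfies
\[
\mathcal L\Hc_N=\nu\big(\Delta\Uc_N-|\nabla\Uc_N|^2\big)+\gamma\big(dN-|V|^2\big)\le C.
\]
The sublevel sets of $\Hc_N$ are compact and free of collisions. By It\^o's formula and a stopping argument, the local strong solution is therefore global.

For $\sigma>0$, choose a smooth even $\g_\sigma$ with $-C\le\g_\sigma\le\g$ and $\g_\sigma=\g$ on $\{|x|\ge\sigma\}$. Replace $\g$ by $\g_\sigma$ and $\gamma$ by $\gamma+\sigma$. The resulting diffusion is uniformly elliptic, has a smooth Lipschitz drift, and preserves the corresponding Gibbs measure. For its law $f_{N,\sigma}$, the relations \eqref{eq:score}--\eqref{eq:weak} are classical, and the initial free energy is at most $\Fc_N(f_N^0)$.

The noise is additive and the solution of \eqref{eq:SDE} avoids collisions. So the regularized trajectories converge to it almost surely, locally uniformly in time. In particular, $f^t_{N,\sigma}\to f_N^t$ narrowly for every $t$. The relative entropy with respect to $M^{\otimes N}$ and the potential energy are lower semicontinuous along this convergence.

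We now use the following fact \cite[Theorem 5.4.4]{AGS}. If probability measures $\mu_\sigma$ converge narrowly to $\mu$ and $\xi_\sigma$ is bounded in $L^2(\mu_\sigma)$, then a subsequence of $\xi_\sigma\mu_\sigma$ converges in distributions to some $\xi\mu$, with $\|\xi\|_{L^2(\mu)}\le\liminf\|\xi_\sigma\|_{L^2(\mu_\sigma)}$. Applied to $f_{N,\sigma}^tdt$ on bounded time intervals, it produces the fields $\xi_k$, and also $\xi_k'$ if $\gamma>0$, and it gives \eqref{eq:FEineq}. If $\gamma=0$, the fields $\sigma\xi'_{k,\sigma}$ have norm $O(\sqrt\sigma)$ and disappear in the limit.

Finally, \eqref{eq:score} and \eqref{eq:weak} are linear in $(f_N,\xi_kf_N,\xi_k'f_N)$. The potential appears only in \eqref{eq:score}, which is tested away from collisions. Both identities therefore pass to the limit. \qed

\end{document}
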